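\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\meas}{meas}

\title[The constant in Vinogradov's mean value theorem]{The constant in Vinogradov's mean value theorem and a uniform $k$th derivative test}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11L15, 11L07; Secondary: 11P55}
\keywords{Vinogradov's mean value theorem, Weyl sums, derivative tests, large values.}

\begin{document}

\begin{abstract}
We determine how the constant in Vinogradov's mean value theorem grows with the degree $k$. With $K=k(k+1)/2$ and $C$ an absolute constant, we show that
$$J_{s,k}(X)\le (Ck^2)^{K}X^{2s-K},\qquad X\ge 1,\quad s\ge Ck^2\log^3k.$$
When such an $s$ is polynomial in $k$, the logarithm of the best constant is asymptotic to $k^2\log k$. The previous bound was $O(k^3\log k)$. We also obtain a $k$th derivative test and a Weyl inequality with exponent $c/(k^2\log k)$ and leading constant $2$. These give cancellation in sums of length $N$ for degrees up to $(\log N)^{1/2-o(1)}$, in place of $(\log N)^{1/3-o(1)}$.
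\end{abstract}

\maketitle

\section{Introduction}
Most estimates for exponential sums of large degree rest on Vinogradov's mean value theorem \cite{Vi35}. For integers $k\ge2$ and $s,X\ge1$, write $e(x):=\exp(2\pi i x)$, $K:=k(k+1)/2$ and
\[
P_\alpha(x):=\sum_{j=1}^k\alpha_jx^j,\quad f(\alpha;X):=\sum_{n=1}^Xe(P_\alpha(n)),\quad J_{s,k}(X):=\int_{[0,1)^k}|f(\alpha;X)|^{2s}\,\mathrm{d}\alpha .
\]
For fixed $k$, the size of $J_{s,k}(X)$ is now known. Bourgain, Demeter and Guth \cite{BDG} and Wooley \cite{Wo19} proved that $J_{s,k}(X)\ll_{s,k,\varepsilon}X^{\varepsilon}(X^s+X^{2s-K})$, and the factor $X^\varepsilon$ may be dropped when $s>K$.

In many applications, however, the degree grows with the length of the sum. One then needs to know the size of
\[
D(s,k):=\sup_{X\ge1}\frac{J_{s,k}(X)}{X^{2s-K}}
\]
(see the discussion in \cite[\S1]{Wo12}). The explicit forms of the classical method, due to Stechkin \cite{St75}, Arkhipov, Chubarikov and Karatsuba \cite[Ch.~3]{ACK} and Ford \cite{Fo}, all carry constants of the shape $\exp(O(k^3\log k))$. In particular, $\log D(s,k)\ll k^3\log k$ once $s$ is a large multiple of $k^2\log k$. Steiner \cite{St19} made efficient congruencing effective, which lowers the number of variables to $O(k^2)$ at the cost of a larger constant. We know of no bound for $\log D(s,k)$ of smaller order.

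In this paper we find the true order of $\log D(s,k)$, together with an asymptotic formula when $s$ is slightly larger.

\begin{theorem}\label{thm}
There is an absolute constant $C$ such that the following hold for all $k\ge2$.
\begin{enumerate}
\item[(i)] If $s\ge Ck^2\log k$, then $D(s,k)\le k^{Ck^2}$.
\item[(ii)] If $s\ge Ck^2\log^3k$, then $D(s,k)\le (Ck^2)^K$.
\item[(iii)] For every $s\ge1$ we have $D(s,k)\ge\big(K/(e\log(s+1))\big)^K$.
\end{enumerate}
\end{theorem}

For example, if $Ck^2\log^3k\le s\le k^{100}$ and $k$ is large, then
\[
\log D(s,k)=k^2\log k+O(k^2\log\log k).
\]
Part (ii) improves on the trivial bound $J_{s,k}(X)\le X^{2s}$ as soon as $X>Ck^2$, whereas the classical estimates do so only when $X$ is exponentially large in $k$. For fixed $k$, the results of \cite{BDG,Wo19} need fewer variables than Theorem \ref{thm} does (see \S\ref{sec:end}).

\subsection{Derivative tests and Weyl's inequality}
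Suppose that $0<\lambda\le\phi^{(k)}(x)\le h\lambda$ on $[0,N]$. To compare the known bounds for $\sum_{n\le N}e(\phi(n))$, take $\lambda=1/N$ and $h=2$. Van der Corput's test \cite[Thm.~5.13]{Ti} has an absolute constant, but saves only $N^{1/(2^k-2)}$. Heath-Brown's test \cite{HB} saves $N^{1/(k(k-1))-\varepsilon}$, with a constant whose dependence on $k$ is not specified. Vinogradov's test \cite[Ch.~VI]{Ti} saves $N^{c/(k^2\log k)}$, with a constant that grows at least exponentially in $k$. The same is true of the explicit Weyl inequalities obtained from the classical mean value theorem (see \cite[Ch.~II]{Ko92}).

The bilinear method of Korobov \cite{Ko58} and Vinogradov \cite{Vi58} avoids this constant for special phases such as $t\log x$, but it needs information about many derivatives at once. We remove the constant using one derivative, or one coefficient.

\begin{corollary}\label{cor1}
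There is an absolute constant $c>0$ with the following property. Let $k\ge3$ and $N\ge1$ be integers. Suppose that $\phi$ has $k$ continuous derivatives on $[0,N]$, and that $0<\lambda\le\phi^{(k)}(x)\le h\lambda$ there. Then
\[
\Big|\sum_{n=1}^Ne(\phi(n))\Big|\le 2N\Big(h^2\lambda^{1/2}+h^2N^{-1}\lambda^{-1/k}\Big)^{c/(k^2\log k)}.
\]
\end{corollary}

\begin{corollary}\label{cor2}
There is an absolute constant $c>0$ such that if $k\ge2$ and $|\alpha_k-a/q|\le q^{-2}$ with $(a,q)=1$, then
\[
|f(\alpha;N)|\le2N\big(q^{-1}+N^{-1}+qN^{-k}\big)^{c/(k^2\log k)}.
\]
\end{corollary}

In the example above, van der Corput's test gives cancellation only for $k\ll\log\log N$, and Vinogradov's for $k\le(\log N)^{1/3-o(1)}$. Corollary \ref{cor1} gives it whenever $k^2\log k=o(\log N)$. By Corollary \ref{cor2}, the same range is admissible for any polynomial with leading coefficient $\sqrt2$, whatever its other coefficients.

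\subsection{Approach}
Each step of the classical iteration shortens the range of summation by a factor of about $X^{1/k}$. This factor must be at least $2$, so the iteration stalls when $X$ is about $2^k$. The trivial bound at that point costs $2^{kK}$, which accounts for the exponent $k^3$.

We instead bound the measure of the set of $\alpha$ for which $|f(\alpha;X)|\ge\delta X$. Such a polynomial is first specified on an interval of length $(2k/\delta)^{O(1)}$, and the interval is then enlarged in small steps, from length $x$ to length $x^{1+c/k^2}$. An interpolation inequality shows that, on a short piece of the new part, the polynomial is already determined apart from its slope. If the sum over that piece is large, the large sieve leaves only $O(\delta^{-2})$ choices for the slope. Steps containing few such pieces are more expensive, and we limit their total cost with the Hardy--Littlewood maximal inequality. When $\delta$ is near $1$, most steps cost nothing, and this gives the sharp constant.

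Nested intervals and translation of the variable both go back to Vinogradov. Iterating on the measure of the set of large values, with the help of a Hal\'asz--Montgomery argument \cite[Ch.~7]{Mo}, is also the viewpoint of Chow and Dietmann \cite{CD} in their recent work on Waring's problem. Lemma \ref{interp} is a variant, for unevenly spaced points, of an inequality of Coppersmith and Rivlin \cite{CR}. The use of Markov's inequality in \S\ref{sec:near} follows Ehlich and Zeller \cite{EZ}. The corollaries are deduced by standard arguments, as in \cite{HB} and \cite[Ch.~4]{Mo}.

\subsection{Structure of this paper}
Section \ref{sec:tools} contains the facts we need about polynomials and dense sets of integers. In \S\ref{sec:main} we estimate the set of large values and prove Theorem \ref{thm}. The two corollaries are proved in \S\ref{sec:cor}.

Throughout, $C$ denotes an absolute constant that may change from line to line, and all implied constants are absolute. We write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and $\|g\|_I$ for the maximum of $|g|$ on $I$.

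\section{Polynomial inequalities and gaps in dense sets}\label{sec:tools}
Let $g$ be a real polynomial of degree at most $k$, and let $I$ be a closed interval of length $L$. The Markov brothers' inequality \cite[Ch.~5]{BE} implies that
\begin{equation}\label{markov}
\|g^{(m)}\|_I\le\frac1{m!}\Big(\frac{2k^2}{L}\Big)^m\|g\|_I,\qquad m\ge0.
\end{equation}
Since $(2k^2)^m/m!^2\le e^{2\sqrt2k}$, it follows that
\begin{equation}\label{coeff}
\frac{|g^{(m)}(0)|}{m!}\le e^{3k}L^{-m}\|g\|_I\qquad\text{if }0\in I.
\end{equation}
The Remez inequality \cite[Ch.~5]{BE} gives, for $V\subset I$ of positive measure,
\begin{equation}\label{remez}
\|g\|_I\le\Big(\frac{4L}{\meas V}\Big)^{\deg g}\sup_V|g|.
\end{equation}
Our first lemma plays the role of \eqref{remez} when $V$ is a discrete set.

\begin{lemma}[Interpolation inequality]\label{interp}
Let $x,\tau>0$, and let $g$ be a real polynomial of degree at most $k$, where $k\ge2$. Suppose that for every $0<w\le x$ the interval $[we^{-\tau},w]$ contains a point at which $|g|\le1$. Then $\|g\|_{[0,x]}\le8\exp(35k^2\tau)$.
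\end{lemma}
\begin{proof}
Let $M=\|g\|_{[0,x]}=|g(w)|$. If $w=0$ then $M\le1$ by continuity, so suppose that $w>0$. Put $m=\min\{k+1,\lceil22k^2\tau\rceil\}$. For $1\le l\le m$ choose $y_l\in[we^{-(2l-1)\tau},we^{-(2l-2)\tau}]$ with $|g(y_l)|\le1$. Then
\[
0\le w-y_l\le2l\tau w,\qquad |y_l-y_i|\ge|l-i|\tau we^{-2m\tau}.
\]
By Lagrange interpolation, there is some $\xi\in[0,x]$ with
\[
g(w)=\sum_{l=1}^mg(y_l)\prod_{i\ne l}\frac{w-y_i}{y_l-y_i}+\frac{g^{(m)}(\xi)}{m!}\prod_{l=1}^m(w-y_l).
\]
The $l$th term of the sum is at most $\binom ml(2e^{2m\tau})^{m-1}$ in modulus, so the sum is at most $(4e^{2m\tau})^m$. The remainder vanishes if $m=k+1$. Otherwise, by \eqref{markov}, it is at most
\[
M\frac{(4k^2\tau)^m}{m!}\le M\Big(\frac{4ek^2\tau}m\Big)^m\le\frac M2.
\]
Hence $M\le2\cdot4^me^{2m^2\tau}$. The result follows from $m\le22k^2\tau+1$ and $m\le3k/2$.
\end{proof}

We locate short intervals carrying a large sum by means of a lemma of Pliss \cite{Pl}.

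\begin{lemma}\label{pliss}
Let $0\le b<a\le1$, and let $u(0),\ldots,u(X-1)\le1$ be real numbers with sum at least $aX$. Then at least $(a-b)X/(1-b)$ integers $y\in[0,X)$ satisfy
\[
\sum_{y\le n<y+H}u(n)\ge bH\qquad\text{for all integers }1\le H\le X-y.
\]
\end{lemma}
\begin{proof}
Move from $0$ to $X$ as follows. From a point $y$ with the stated property, go to $y+1$. From any other point, go to $y+H$ for some $H$ violating the inequality. If there are $G$ moves of the first kind, then $aX\le G+b(X-G)$.
\end{proof}

The next lemma measures the gaps of a set as seen from one of its own points, on a logarithmic scale.

\begin{lemma}\label{gaps}
Let $T$ be a non-empty set of integers in $[0,X)$, and let $0<\rho\le1/2$. For $t\in T$, let $B(t)$ be the integral of $\mathrm{d}r/r$ over those $r\in[1/\rho,X-t]$ for which $[t+(1-\rho)r,\,t+r]$ does not meet $T$. Then
\[
\frac1{|T|}\sum_{t\in T}B(t)\ll\log\frac1\rho\,\log\frac X{|T|}.
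\]
\end{lemma}
\begin{proof}
For real $z\ge\min T$, let $d(z)$ be the distance from $z$ to the largest element of $T$ not exceeding $z$. Let $Z$ be the set of $z\in[\min T,X]$ with $d(z)>1$, so that $\meas Z\le X-|T|$. If $r$ contributes to $B(t)$ and $z=t+r$, then $1\le\rho r<d(z)\le r$. Therefore
\[
\sum_{t\in T}B(t)\le\int_Z\sum_{\substack{t\in T\\ d(z)\le z-t<d(z)/\rho}}\frac{\mathrm{d}z}{z-t}\ll\log\frac1\rho\int_ZM(z)\,\mathrm{d}z,
\]
where we split the inner sum dyadically and put $M(z):=\sup_{r\ge1}|T\cap[z-r,z]|/r$. We have $M\le2$, and the maximal inequality gives $\meas\{M>v\}\le C|T|/v$. Thus
\[
\int_ZM(z)\,\mathrm{d}z\le\int_0^2\min\Big\{X-|T|,\frac{C|T|}v\Big\}\,\mathrm{d}v\ll|T|\log\frac X{|T|}.
\]
For $|T|\ge X/2$, the last step uses $\log(X/|T|)\ge(X-|T|)/X$. For $|T|<X/2$, it follows on splitting the integral at $v=|T|/X$.
\end{proof}

\section{Bounds on the large values of Weyl sums}\label{sec:main}
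In this section we fix $k\ge2$ and $X\ge1$. For $0<\delta\le1$ and an integer $0\le t\le X$, let
\[
E_t(\delta):=\Big\{\alpha\in\mathbb R^k:\Big|\sum_{-t<n\le X-t}e(P_\alpha(n))\Big|\ge\delta X\Big\}.
\]
Replacing $P_\alpha(x)$ by its \emph{translate} $P_\alpha(x+t)-P_\alpha(t)$ defines a measure-preserving automorphism of $(\mathbb R/\mathbb Z)^k$ which takes $E_0(\delta)$ to $E_t(\delta)$. Hence
\[
\mu(\delta):=\meas\big(E_t(\delta)\cap[0,1)^k\big)
\]
does not depend on $t$. Let $\Lambda=\Lambda(k,X)$ be the least non-negative number such that
\begin{equation}\label{Lambda}
\mu(\delta)\le(2/\delta)^{\Lambda}X^{-K},\qquad0<\delta\le1.
\end{equation}
It exists because \eqref{Lambda} holds trivially with exponent $K\log_2X$. We will bound $\Lambda$ in terms of its own logarithm.

Let $A$ be a sufficiently large absolute constant, and put
\begin{equation}\label{Y}
Y=Y(\delta):=\min\big\{\delta X/16,\ (2/\delta)^{A(\Lambda+k^2)}\big\}.
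\end{equation}
By a \emph{difference} from a set $F\subset\mathbb R^k$ we mean a polynomial $R=P_\alpha-P_{\alpha'}$ with $\alpha,\alpha'\in F$. We always write $R(x)=\sum_{j=1}^k\beta_jx^j$.

\subsection{Reduction to an interval of length $Y$}
We first show that it is enough to control the differences roughly on $[0,Y]$.

\begin{lemma}\label{closing}
Suppose that $Y\ge1$. Let $F\subset E_t(\delta)$ be measurable, and suppose that every difference from $F$ satisfies
\begin{equation}\label{rough}
|\beta_j|\le e^{3k}Y^{2/3-j},\qquad1\le j\le k.
\end{equation}
Then $\meas F\le(2/\delta)^{Ck^2}X^{-K}$.
\end{lemma}
\begin{proof}
Put $\eta=\delta^2/2$, and call a difference \emph{correlated} if $\beta\in E_t(\eta)$. We first arrange that every correlated difference satisfies
\begin{equation}\label{slow}
\|R'\|_{[-X,X]}\le1/2.
\end{equation}

\subsubsection*{Case 1: $Y=\delta X/16$}
By \eqref{rough}, we have $|\beta_j|\le e^{3k}(16/\delta)^jX^{1-j}$. So $F$ is covered by $(2/\delta)^{Ck^2}$ boxes with sides $X^{1-j}/(2k^2)$, and we may treat each box separately. Within one box, all differences satisfy \eqref{slow}.

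\subsubsection*{Case 2: $Y=(2/\delta)^{A(\Lambda+k^2)}$}
Put $M=\lceil(8/\eta)^\Lambda(16k^2/\eta)^k2^K\rceil$. As $A$ is large and $Y\le X$, we have
\begin{equation}\label{Msmall}
|\beta_j|\le Y^{-j/4},\qquad M\le Y^{1/4}/8,\qquad M\le\eta X/4.
\end{equation}
Let $R$ be correlated. For each integer $0\le m\le M$, the coefficient vector of $R(x+m)-R(m)$ lies in $E_t(\eta/2)$. The box centred at this vector with sides $\eta(2X)^{-j}/(16k^2)$ therefore lies in $E_t(\eta/4)$. By \eqref{Lambda}, the total volume of these $M+1$ boxes exceeds $\mu(\eta/4)$, so two of them meet modulo $1$. Thus there are $0\le m<m'\le M$ such that the coefficients $\gamma_j$ of $\Delta(x):=R(x+m')-R(x+m)$ satisfy
\[
\|\gamma_j\|\le(2X)^{-j}/(16k^2),\qquad j\ge1.
\]
On the other hand, \eqref{Msmall} gives $|\gamma_j|\le\sum_{i>j}(2M)^i|\beta_i|<1/2$. So the same bound holds for $|\gamma_j|$, and $|\Delta'|\le1/(32X)$ on $[-2X,2X]$. With $d=m'-m$, this yields
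\[
|R'(v+d)-R'(v)|\le1/(32X),\qquad|v|\le X.
\]
Every point of $[-X,X]$ is at most $X+1$ steps of length $d$ from $[0,d]$. On that interval, $|R'|\le\sum_jj8^{-j}<1/4$ by \eqref{Msmall}. This proves \eqref{slow}.

\smallskip
We now treat both cases together. Let $R$ be correlated, and put $I=[-t,X-t]$. We claim that
\begin{equation}\label{smooth}
\|R'\|_I\le k(8/\eta)^k/X.
\end{equation}
This follows from \eqref{slow} if $k>\eta X/4$, so assume otherwise. Let $\nu=8k/(\eta X)$ and $V=\{x\in I:|R'(x)|<\nu\}$. The set $V$ consists of at most $k$ intervals. Its complement in $I$ splits into at most $2k$ intervals on which $R'$ is monotonic and $\nu\le|R'|\le1/2$. By the Kuzmin--Landau inequality \cite{La}, the sum of $e(R(n))$ over each of these has modulus at most $1/\nu$. Hence
\[
\eta X\le2k/\nu+\meas V+k,
\]
so $\meas V\ge\eta X/2$, and \eqref{smooth} follows from \eqref{remez}.

By \eqref{smooth} and \eqref{coeff}, every correlated difference has its coefficients in the box
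\[
\mathcal B=\{\beta:|\beta_j|\le ke^{3k}(8/\eta)^kX^{-j}\text{ for }1\le j\le k\},
\]
whose volume is at most $(2/\delta)^{Ck^2}X^{-K}$. Suppose that $\alpha^{(1)},\ldots,\alpha^{(r)}\in F$ have all their pairwise differences outside $\mathcal B$. For suitable $c_i$ of modulus $1$, the Cauchy--Schwarz inequality gives
\[
(r\delta X)^2\le\Big|\sum_{-t<n\le X-t}\sum_{i=1}^rc_ie(P_{\alpha^{(i)}}(n))\Big|^2\le X(rX+r^2\eta X).
\]
Thus $r\le2/\delta^2$. Taking a maximal such family, we cover $F$ by at most $2/\delta^2$ shifts of $\mathcal B$.
\end{proof}

\subsection{The range $0<\delta\le1$}
The following lemma is the heart of the paper.

\begin{lemma}[Large values estimate]\label{large}
We have $\Lambda(k,X)\ll k^2\log k$, uniformly in $X$.
\end{lemma}
\begin{proof}
It suffices to prove that
\begin{equation}\label{goal}
\mu(\delta)\le(2/\delta)^{Ck^2\log(k+\Lambda)}X^{-K},\qquad0<\delta\le1.
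\end{equation}
Indeed, this gives $\Lambda\le Ck^2\log(k+\Lambda)$. Hence $\Lambda\ll k^4$, and substituting this back gives the lemma.

Put $U=(2k/\delta)^A$. If $Y<U$, then $Y=\delta X/16$. In that case $X^K\le(16U/\delta)^K$, and \eqref{goal} follows from $\mu(\delta)\le1$. Assume now that $Y\ge U$. Let $\theta=1/(1050k^2)$, and define $x_0<\cdots<x_n$ by
\[
x_n=Y,\qquad x_j=x_{j-1}^{1+\theta},\qquad U\le x_0<U^{1+\theta}.
\]
Since $\log Y/\log U\le\Lambda+k^2$, we have
\begin{equation}\label{steps}
n\ll k^2\log(k+\Lambda).
\end{equation}
For $1\le j\le n$, put $I_j=[x_{j-1},x_j]$ and $H_j=\lceil x_j^{1/2}\rceil$. The length $|I_j|$ is at least $\theta x_j/2$, so $H_j+2\le|I_j|/6$.

Call $I_j$ \emph{good} for a polynomial $P$ if a proportion at least $\delta/16$ of the integers $y\in I_j$ satisfy
\begin{equation}\label{test}
y+H_j\le x_j\qquad\text{and}\qquad\Big|\sum_{m=1}^{H_j}e(P(y+m))\Big|\ge\frac{\delta H_j}2.
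\end{equation}
Otherwise call it \emph{bad}.

\subsubsection*{Step 1: choosing the origin}
Let $\alpha\in E_0(\delta)$. We claim that for at least $\delta X/16$ integers $t\in[0,X)$, the translate of $P_\alpha$ by $t$ satisfies
\begin{equation}\label{badcost}
\prod_{I_j\text{ bad}}x_j\le(2/\delta)^{Ck^2\log k}.
\end{equation}
Let $2\pi\psi$ be the argument of $f(\alpha;X)$. Apply Lemma \ref{pliss} to $u(m)=\cos2\pi(P_\alpha(m+1)-\psi)$, with $a=\delta$ and $b=\delta/2$. This gives a set $S$ of at least $\delta X/2$ integers $y\in[0,X)$ such that
\[
\Big|\sum_{m=1}^He(P_\alpha(y+m))\Big|\ge\frac{\delta H}2,\qquad1\le H\le X-y.
\]
Applying the lemma again to the indicator function of $S$ gives a set $T$ of at least $\delta X/4$ integers $z\in[0,X)$ such that
\[
|S\cap[z,z+H)|\ge\delta H/4,\qquad1\le H\le X-z.
\]
Use Lemma \ref{gaps} with $\rho=\theta/8$. At least half of the $t\in T$ have
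\begin{equation}\label{Bt}
B(t)\ll\log k\,\log(2/\delta),
\end{equation}
and at most $Y\le|T|/4$ elements of $T$ exceed $X-Y$. So at least $\delta X/16$ elements $t\in T$ satisfy both \eqref{Bt} and $t\le X-Y$. Fix one of them.

Suppose that $t+z\in T$ for some $z\in[x_{j-1},(x_{j-1}x_j)^{1/2}]$. Put $H=\lfloor x_j\rfloor-H_j-z$, so that $H\ge|I_j|/3$. At least $\delta|I_j|/12$ integers $y\in[z,z+H)$ have $t+y\in S$, and each of them satisfies \eqref{test} for the translate. Since $I_j$ contains at most $4|I_j|/3$ integers, it is good.

Consequently, if $I_j$ is bad, then $T$ misses $t+[x_{j-1},(x_{j-1}x_j)^{1/2}]$. Put $\tau_j=\log(x_j/x_{j-1})=\theta\log x_{j-1}$, which is at least $\theta$. Every $r\in[x_{j-1}e^{\tau_j/4},x_{j-1}e^{\tau_j/2}]$ has $(1-\rho)r\ge x_{j-1}$, and so contributes to $B(t)$. Therefore
\[
B(t)\ge\sum_{I_j\text{ bad}}\frac{\tau_j}4\ge\frac\theta8\sum_{I_j\text{ bad}}\log x_j.
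\]
Together with \eqref{Bt}, this proves the claim.

Now average over $t$. For some $t$, the set of $\alpha\in E_t(\delta)\cap[0,1)^k$ for which $P_\alpha$ satisfies \eqref{badcost} has measure at least $\delta\mu(\delta)/16$. Divide this set according to which intervals are bad, and then into boxes with sides $k^{-2}x_0^{-j}$. We obtain a subset $F_0$, whose points all have the same bad intervals, with
\begin{equation}\label{F0}
\mu(\delta)\le(16/\delta)\,2^n(2k^2)^kU^{2K}\meas F_0.
\end{equation}
For a difference $R$, write $g(y)=yR'(y)$. Every difference from $F_0$ has $\|g\|_{[0,x_0]}\le1$.

\subsubsection*{Step 2: enlarging the interval}
We may assume that $\mu(\delta)>0$. We construct sets $F_0\supset F_1\supset\cdots\supset F_n$ and integers $y_j\in I_j$ such that every difference from $F_j$ satisfies
\begin{equation}\label{nodes}
|g(y_i)|\le2x_i^{1/2},\qquad1\le i\le j.
\end{equation}
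Suppose that $F_{j-1}$ has been constructed, and put $\tau=3\theta\log x_j$. For $0<w\le x_j$, the interval $[we^{-\tau},w]$ either meets $[0,x_0]$ or contains two of the intervals $I_1,\ldots,I_j$. In the latter case it contains some $y_i$ with $i<j$. Lemma \ref{interp}, applied to $g/(2x_j^{1/2})$, shows that every difference from $F_{j-1}$ has
\begin{equation}\label{predict}
\|g\|_{[0,x_j]}\le16x_j^{1/2}\exp(35k^2\tau)=16x_j^{3/5}.
\end{equation}
On $I_j$ we have $y\ge x_j^{0.999}$, $R'=g/y$ and $R''=g'/y-g/y^2$. By \eqref{markov}, and since $x_j\ge U$ with $A$ large,
\begin{equation}\label{linear}
\|R'\|_{I_j}\le16x_j^{-0.399}\le\frac14,\qquad H_j^2\|R''\|_{I_j}\le192k^2x_j^{-0.398}\le\frac\delta{100}.
\end{equation}
Fix $\alpha^*\in F_{j-1}$. Once $y_j$ is chosen, we write $\xi(\alpha)=(P_\alpha-P_{\alpha^*})'(y_j)$, which lies in $[-1/4,1/4]$ for $\alpha\in F_{j-1}$. To secure \eqref{nodes}, it is enough to confine $\xi(\alpha)$ to an interval of length $2/H_j$.

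If $I_j$ is bad, choose any integer $y_j\in I_j$ and keep the most popular such interval. This gives $\meas F_j\ge x_j^{-1}\meas F_{j-1}$.

If $I_j$ is good, then by averaging there is some $y_j$ for which \eqref{test} holds, with $y=y_j$ and $P=P_\alpha$, on a proportion at least $\delta/16$ of $F_{j-1}$. For these $\alpha$, Taylor's theorem and \eqref{linear} give
\[
|W(\xi(\alpha))|\ge\frac{\delta H_j}4,\qquad\text{where}\quad W(\xi):=\sum_{m=1}^{H_j}e(P_{\alpha^*}(y_j+m))e(m\xi).
\]
The large sieve \cite{MV} gives $\sum_r|W(\xi_r)|^2\le2H_j^2$ for any points $\xi_r$ that are $1/H_j$-separated modulo $1$. So these values $\xi(\alpha)$ lie in at most $32\delta^{-2}$ intervals of length $2/H_j$. Keeping the most popular one gives $\meas F_j\ge(\delta^3/512)\meas F_{j-1}$.

\subsubsection*{Step 3: conclusion}
By \eqref{predict}, or trivially if $n=0$, every difference from $F_n$ has $\|g\|_{[0,Y]}\le Y^{2/3}$. The coefficients of $g$ are $j\beta_j$, so \eqref{coeff} gives \eqref{rough}. Lemma \ref{closing} now shows that
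\[
\meas F_0\le\Big(\frac{512}{\delta^3}\Big)^n\Big(\prod_{I_j\text{ bad}}x_j\Big)(2/\delta)^{Ck^2}X^{-K}.
\]
Combining this with \eqref{steps}, \eqref{badcost} and \eqref{F0} proves \eqref{goal}.
\end{proof}

\subsection{The case of $\delta$ close to $1$}\label{sec:near}
When $\delta$ is near $1$, the polynomial is nearly constant modulo $1$ at most integers. We can then work with its values instead of its slopes, and start from an interval of length $O(k^2)$.

\begin{lemma}\label{near}
Let $\varepsilon=10^{-5}/\log^2k$. Then $\mu(1-\varepsilon)\le(Ck^2)^KX^{-K}$.
\end{lemma}
\begin{proof}
Take $\delta=1-\varepsilon$ in \eqref{Y}. If $Y<Ak^2$, then $X\ll k^2$ and the result is trivial. Otherwise, put $\theta=1/(100k^2)$ and define
\[
x_n=Y,\qquad x_j=(1+\theta)x_{j-1},\qquad Ak^2\le x_0<(1+\theta)Ak^2,\qquad I_j=[x_{j-1},x_j].
\]
By Lemma \ref{large}, we have $n\ll k^2\log Y\ll k^5$. We now call $I_j$ \emph{good} for $P$ if more than half of its integers $y$ satisfy $\|P(y)\|\le1/50$, and \emph{bad} otherwise.

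Let $\alpha\in E_0(\delta)$, and let $2\pi\psi$ be the argument of $f(\alpha;X)$. Let $S$ be the set of integers $m\in[0,X)$ with $\|P_\alpha(m)-\psi\|\le1/100$. Since $1-\cos2\pi v\ge8\|v\|^2$, we have
\[
|S|\ge X-1250\varepsilon X-1\ge(1-1300\varepsilon)X.
\]
Lemma \ref{pliss} with $b=2/3$ gives a set $T\subset S$, with $|T|\ge(1-3900\varepsilon)X\ge9X/10$, such that $|S\cap[z,z+H)|\ge2H/3$ for $z\in T$ and $1\le H\le X-z$. By Lemma \ref{gaps} with $\rho=\theta/25$, at least $X/4$ elements $t\in T$ satisfy $t\le X-Y$ and $B(t)\ll\varepsilon\log k$.

Consider the translate $P$ of $P_\alpha$ by such a $t$. Since $t\in S$, we have $\|P(y)\|\le1/50$ whenever $t+y\in S$. Suppose that $t+z\in T$ for some $z$ in the first tenth of $I_j$. Then $I_j$ contains at least $3|I_j|/5-1$ such $y$, so it is good, because $|I_j|\ge A/100$. Hence, if $I_j$ is bad, every $r\in[(1+\theta/20)x_{j-1},(1+\theta/10)x_{j-1}]$ contributes to $B(t)$. The number of bad intervals is therefore at most
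\[
CB(t)/\theta\le b,\qquad\text{where }b:=Ck^2/\log k.
\]
The number of possible sets of bad intervals is at most $(n+1)^b\le e^{Ck^2}$.

As before, we average over $t$, fix the set of bad intervals, and divide into boxes, now with sides $x_0^{-j}/(4k)$. This gives $F_0\subset E_t(\delta)$ with
\begin{equation}\label{F0near}
\mu(\delta)\le4e^{Ck^2}(8k)^kx_0^K\meas F_0\le(Ck^2)^K\meas F_0,
\end{equation}
such that every difference from $F_0$ has $\|R\|_{[0,x_0]}\le1/4$.

We construct $F_0\supset\cdots\supset F_n$ so that every difference from $F_j$ has $\|R\|_{[0,x_j]}\le1/4$. Let $R$ be a difference from $F_{j-1}$, and put $M=\|R\|_{[0,x_j]}$. By \eqref{markov}, $R$ varies by at most $2k^2\theta M=M/50$ on $I_j$. So $M\le1/4+M/50$. It follows that $M\le0.26$, and that $R$ varies by at most $0.01$ on $I_j$.

If $I_j$ is good, the two polynomials defining $R$ are both within $1/50$ of an integer at some common $y\in I_j$. Then $\|R(y)\|\le1/25$, and hence $|R(y)|\le1/25$. So we may take $F_j=F_{j-1}$.

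If $I_j$ is bad, the values $P_\alpha(x_j)$ with $\alpha\in F_{j-1}$ lie in an interval of length $0.26$. Let $F_j$ correspond to the more popular half of this interval. Its differences satisfy $\|R\|_{I_j}\le0.14$.

Thus $\meas F_0\le2^b\meas F_n$. By \eqref{coeff}, the differences from $F_n$ satisfy \eqref{rough}, so Lemma \ref{closing} gives $\meas F_n\le e^{Ck^2}X^{-K}$. The result follows from \eqref{F0near}.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
By Lemma \ref{large}, there is a positive integer $s_0\ll k^2\log k$ with $\Lambda\le s_0$ for all $X$. If $s\ge s_0$, then \eqref{Lambda} gives
\[
X^{-2s}J_{s,k}(X)=\int_0^12s\delta^{2s-1}\mu(\delta)\,\mathrm{d}\delta\le\frac{2s}{2s-\Lambda}2^\Lambda X^{-K}\le2^{s_0+1}X^{-K}.
\]
This proves (i).

Next, separate the points of $E_0(1-\varepsilon)$ from the rest. Lemma \ref{near} and the last estimate give
\[
X^{K-2s}J_{s,k}(X)\le(Ck^2)^K+(1-\varepsilon)^{2(s-s_0)}2^{s_0+1}.
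\]
The last term is at most $1$ once $s\ge s_0+s_0/\varepsilon$. Since $s_0/\varepsilon\ll k^2\log^3k$, this proves (ii).

For (iii), take $X=\lceil K/\log(s+1)\rceil$. By orthogonality, $J_{s,k}(X)$ is at least the number of pairs of tuples in $\{1,\ldots,X\}^s$ that are permutations of one another. There are at most $(s+1)^{X-1}\le e^K$ tuples up to permutation. The Cauchy--Schwarz inequality now gives $J_{s,k}(X)\ge e^{-K}X^{2s}$, so $D(s,k)\ge(X/e)^K$. \qed

\section{Proofs of Corollaries \ref{cor1} and \ref{cor2}}\label{sec:cor}
Both corollaries use Lemma \ref{large} in the following form.

\begin{lemma}\label{arcs}
Let $d\ge2$, $H\ge1$ and $1\le i\le d$ be integers, and let $0<\eta\le1$. There are at most $(2/\eta)^{Cd^2\log d}$ arcs of length $H^{-i}$ in $\mathbb R/\mathbb Z$ whose union contains $\alpha_i$ for every $\alpha\in\mathbb R^d$ with $|f(\alpha;H)|\ge\eta H$.
\end{lemma}
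\begin{proof}
Take a maximal family of such $\alpha$ whose $i$th coordinates are more than $H^{-i}/2$ apart modulo $1$. The boxes centred at these points with sides $\eta H^{-j}/(8d)$ are disjoint modulo $1$, and $|f|\ge\eta H/2$ on each of them. By \eqref{Lambda}, there are at most $(8d/\eta)^d(4/\eta)^{\Lambda(d,H)}$ boxes. Now apply Lemma \ref{large}.
\end{proof}

\subsection{The $k$th derivative test}
Let the sum in Corollary \ref{cor1} have modulus $\delta N>0$, and put $\Theta=h^2\lambda^{1/2}+h^2N^{-1}\lambda^{-1/k}$. We must show that
\begin{equation}\label{theta}
1\le(2/\delta)^{Ck^2\log k}\,\Theta.
\end{equation}
We may assume that $\lambda<1$. Put $H_0=(\delta/(100h\lambda))^{1/k}$. If $H_0<1$ or $H_0>\delta N/8$, then $\Theta\ge\delta/100$ and \eqref{theta} holds. Otherwise let $H=\lfloor H_0\rfloor$, so that $H_0/2\le H\le\lambda^{-1/k}$.

The original sum differs by at most $H$ from
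\[
\frac1H\sum_{m=0}^{N-H}\sum_{x=1}^He(\phi(m+x)).
\]
So the inner sum has modulus at least $\delta H/2$ for at least $3\delta N/8$ values of $m$. Replacing $\phi(m+x)$ by its Taylor polynomial of degree $k-1$ changes the phase by at most $h\lambda H^k\le\delta/100$. Apply Lemma \ref{arcs} with $d=i=k-1$ and $\eta=\delta/4$. For each of these $m$, it places $\phi^{(k-1)}(m)/(k-1)!$ in one of $(2/\delta)^{Ck^2\log k}$ arcs of length $H^{1-k}$.

The function $\phi^{(k-1)}/(k-1)!$ has derivative at least $\lambda/k!$, and it increases by at most $h\lambda N$ on $[0,N]$. The number of $m$ corresponding to one arc is therefore at most
\[
(h\lambda N+2)\Big(1+\frac{k!H^{1-k}}\lambda\Big)\ll\frac{2^kk!\,h^2}\delta(\lambda N+1)H\le\frac{2^kk!}{\delta}N\Theta.
\]
Here we used $H^{-k}\le100\cdot2^kh\lambda/\delta$. Summing over the arcs gives \eqref{theta}. \qed

\subsection{Weyl's inequality}
Let $|f(\alpha;N)|=\delta N>0$, and now put $\Theta=q^{-1}+N^{-1}+qN^{-k}$. Again we must prove \eqref{theta}.

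For each integer $0\le m\le\delta N/4$, the translate of $P_\alpha$ by $m$ has a Weyl sum of modulus at least $\delta N/2$. Its coefficient of $x^{k-1}$ is $\alpha_{k-1}+km\alpha_k$. By Lemma \ref{arcs}, the numbers $km\alpha_k$ lie in $(2/\delta)^{Ck^2\log k}$ arcs of length $N^{1-k}$.

Since $|\alpha_k-a/q|\le q^{-2}$, among any $q$ consecutive integers $y$ at most $qN^{1-k}+3$ have $y\alpha_k$ in a given arc. So one arc accounts for at most
\[
(kN/q+1)(qN^{1-k}+3)\ll kN\Theta
\]
values of $m$. There are at least $\delta N/4$ values in all, and \eqref{theta} follows. \qed

\section{Conclusion and future work}\label{sec:end}
For $s$ polynomial in $k$, Theorem \ref{thm} gives the order of $\log D(s,k)$ throughout the classical range $s\ge Ck^2\log k$. It does not reach the range $K<s\ll k^2$, which remains open. For the same reason, the exponents in our corollaries are smaller, by a factor of order $\log k$, than those known for fixed $k$.

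It is natural to ask whether $\mu(\delta)\le(2k/\delta)^{Ck^2}X^{-K}$. This would extend part (i) to $s\ge Ck^2$. Our argument loses a logarithm in two places: in the number of steps \eqref{steps}, and in the factor $\log(1/\rho)$ of Lemma \ref{gaps}. It may be possible to reduce the first loss by replacing the large sieve with derivative tests of growing order, in the manner of \cite{CD}. We do not know how to remove the second.

Finally, parts (ii) and (iii) of Theorem \ref{thm} differ by a factor $(C\log s)^K$. Closing this gap would determine the second term in the asymptotic formula for $\log D(s,k)$.

\end{document}
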